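\documentclass[a4paper,12pt]{article}
\usepackage{parskip}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}
\title{Arnold diffusion in rotor chains and\\ complex scattering maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We prove that a chain of six or more rotors with cosine coupling has Arnold
diffusion for every sufficiently small coupling $\eps$: the momenta change by
order one in a time not exceeding $\exp(C/\sqrt\eps)$. The same holds, in four or
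more degrees of freedom, for every trigonometric polynomial potential whose
spectrum satisfies an explicit condition. No genericity is assumed. The proof
continues scattering maps into a complex domain where their exponentially small
terms have polynomial size.
\end{abstract}

\section{Introduction}

By the Nekhoroshev theorem \cite{Nek}, the actions of an analytic perturbation of
a convex integrable system are almost constant for exponentially long times.
Gelfreich and Vieiro \cite{GV} gave a proof based on discrete averaging, with the
aim of providing tools for the study of Arnold diffusion in concrete systems. The
theorem does not say whether the actions of a given system eventually move.

Arnold's example \cite{Arn} has a second parameter, which is exponentially small
with respect to the first one. The examples which test the Nekhoroshev exponents
\cite{LM,Zh} use perturbations designed separately for each value of the small
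parameter. Diffusion is also known for typical smooth perturbations of convex
systems (see \cite{BKZ,KZ} and references therein), and a recent preprint of
Gulkanov \cite{Gu} treats residual sets of analytic systems. These genericity
results use an infinite-dimensional supply of perturbations. They apply neither to
a prescribed system nor to a prescribed finite-dimensional family, and they give no
bound on the time. For lattices of pendula, diffusion was obtained in \cite{KLS}
with a specially constructed coupling. The closest work known to us is that of
Guardia, Paradela and Seara \cite{GPS} on a degenerate problem of celestial
mechanics. They point out that diffusion had not been established for any given
one-parameter family.

The obstacle is well understood. A drift of order one requires at least two fast
frequencies. The splitting of separatrices is then dominated by harmonics whose
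order grows as the perturbation decreases \cite{DGJS}. For a trigonometric
polynomial these harmonics first appear at unbounded orders of perturbation theory.
The harmonics which can be computed may be exponentially smaller.

In this paper we prove diffusion, with an exponential bound on the time, for
explicit one-parameter families and all small values of the parameter. The simplest
to describe is the chain
\[
H=\sum_{i=1}^n\frac{I_i^2}{2}+\eps\sum_{i=1}^{n-1}\cos(\theta_i-\theta_{i+1}),
\qquad n\ge6 .
\]
We never identify the dominant harmonics. Instead we show that the difference of
two Gaussian densities, centred at distant actions, is almost a coboundary for a
few scattering maps. This is a linear statement, and it can be checked in a complex
domain where two computable harmonics are the largest ones. The coboundary identity
then defines a biased random choice of homoclinic excursions, which produces the
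orbit.

Several ingredients come from earlier work. We use scattering maps \cite{DLS,GLS},
the comparison of two nearby scattering maps \cite{GPS}, and cross forms of return
maps \cite{Sh,GT}. The analysis near a complex singularity of the separatrix follows
Lazutkin's approach (see \cite{Ge}). The harmonics $j\alpha+\beta$ attached to a face
of the Newton polytope were used by Kozlov and Treschev \cite{KT} to prove
non-integrability. Almost invariant functions are obtained by Lochak's method
\cite{Lo} from the embedding theorem of \cite{GV}.

Section~\ref{Se:main} states the results. Section~\ref{Se:nf} prepares a normal form
and outlines the proof. Section~\ref{Se:inner} treats the passage near the
singularity, and Section~\ref{Se:scat} constructs the scattering maps. The diffusing
orbits are obtained in Section~\ref{Se:drift}. Section~\ref{Se:final} discusses the
scope of the results.

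\section{Arnold diffusion for a trigonometric potential\label{Se:main}}

We begin with networks of rotors,
\begin{equation}\label{Eq:rotors}
H=\sum_{i=1}^n\frac{I_i^2}{2M_i}
+\eps\Bigl(\sum_{i<j}a_{ij}\cos(\theta_i-\theta_j)+\sum_i a_i\cos\theta_i\Bigr),
\qquad M_i>0 .
\end{equation}

\begin{thm}[diffusion in rotor networks]\label{Thm:rotors}
Suppose that $n\ge6$, $a_{12}a_{23}a_{34}a_{45}a_{56}\ne0$ and $a_{14}=a_{35}=0$.
Then there are $c,C,\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ the level
$H=\frac12$ contains an orbit with
\[
|I(T)-I(0)|\ge c\qquad\text{for some}\quad 0<T\le\exp(C/\sqrt\eps).
\]
\end{thm}

The theorem covers open and closed chains, Frenkel--Kontorova chains, and boxes in
$\Z^d$ with a side of at least six sites. The masses and the non-zero couplings are
arbitrary.

We deduce it from a more general statement. Let $L$ be a lattice in the Euclidean
space $\R^n$, and let $\cA\subset L\setminus\{0\}$ be finite and symmetric. Consider
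\begin{equation}\label{Eq:H}
H=\tfrac12|I|^2+\eps V(\theta),\qquad V(\theta)=\sum_{k\in\cA}V_ke^{ik\cdot\theta},
\qquad V_{-k}=\overline{V_k}\ne0 .
\end{equation}
Since $L$ is arbitrary, this includes every positive definite quadratic kinetic
energy. We call $\cA$ \emph{admissible} if there are $k_0\in\cA$ and
$\alpha,\beta,\gamma_1,\gamma_2\in\cA'=\cA\setminus\{\pm k_0\}$ with the following
properties, where $\gamma=\gamma_1+\gamma_2$ and $m_k=k\cdot k_0/|k_0|^2$.
\begin{itemize}
\item[(A1)] $|m_k|<1$ for all $k\in\cA'$. Moreover $m_\alpha>0$,
$\alpha\cdot\beta>0$, $m_\gamma\ne0$ and $\gamma_1\cdot\gamma_2\ne0$.
\item[(A2)] The vectors $k_0,\alpha,\beta,\gamma$ form a part of a basis of $L$.
\item[(A3)] There is a linear form $\ell$ with $\ell(\gamma)=m_\gamma$ which equals
$1$ at $k_0,\alpha,\beta$ and is less than $1$ on the rest of $\cA$.
\item[(A4)] No element of $\cA'$ lies in $\Z k_0+\Z\gamma$. The only pairs in $\cA'$
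whose sum lies in $(\Z k_0+\Z\gamma)\setminus\Z k_0$ are $\pm\{\gamma_1,\gamma_2\}$.
\end{itemize}
The first condition in (A1) holds whenever $k_0$ is a longest vector of $\cA$. None
of the conditions involves the amplitudes $V_k$.

\begin{thm}[drift along a resonance]\label{Thm:main}
Let $\cA$ be admissible. Then there are an arc of a circle
$\mathcal C\subset\{|I|=1,\ k_0\cdot I=\gamma\cdot I=0\}$ and constants $C,\eps_0>0$
with the following property. For all $I',I''\in\mathcal C$ and every
$\eps\in(0,\eps_0)$ the level $H=\frac12$ contains an orbit such that
\[
|I(0)-I'|\le C\sqrt\eps,\qquad |I(T)-I''|\le C\sqrt\eps,\qquad
0\le T\le\exp(C/\sqrt\eps).
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{Thm:rotors}]
Here $L=\Z^n$ with $e_i\cdot e_j=\delta_{ij}/M_i$. Take
\[
k_0=e_3-e_4,\quad\alpha=e_3-e_2,\quad\beta=e_1-e_2,\quad
\gamma_1=e_4-e_5,\quad\gamma_2=e_6-e_5 .
\]
Then $m_{e_3}=m\in(0,1)$, $m_{e_4}=m-1$ and the other $m_{e_i}$ vanish, which gives
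(A1). Condition (A2) is clear. For (A3) let $\ell$ take the values
$\frac12,-\frac12,\frac12,-\frac12,0,m-\frac12$ at $e_1,\dots,e_6$ and vanish at the
other $e_i$, and use $a_{14}=0$. For (A4) look at the coefficients of $e_5$ and $e_6$
and use $a_{35}=0$.
\end{proof}

We give two more applications.

\emph{Independent harmonics.} Let $V=\sum a_i\cos(e_i\cdot\theta)$ with all $a_i\ne0$,
where $e_1,\dots,e_n$ is a basis of $L$ and $e_1$ is a longest vector in it. Suppose
that $e_2$ is orthogonal to none of $e_1,e_3,e_4$. After changes of signs,
$e_1\cdot e_2>0$, $e_2\cdot e_3>0$ and $e_1\cdot e_4\le0$. The choice
$(k_0,\alpha,\beta,\gamma_1,\gamma_2)=(e_1,e_2,e_3,e_4,-e_2)$ is admissible, with
$\ell(e_4)=1+m_{e_4}-m_{e_2}$. In particular Theorem~\ref{Thm:main} applies to the
system with four degrees of freedom
\[
H=\tfrac12|I|^2+\eps\bigl(\cos\theta_1+\cos(\theta_1-\theta_2)
+\cos(\theta_1-\theta_3)+\cos(\theta_1-\theta_4)\bigr).
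\]

\emph{Arbitrary trigonometric polynomials.} For $n\ge4$ every finite symmetric subset
of $\Z^n\setminus\{0\}$ becomes admissible after adding, with both signs,
\[
\begin{gathered}
k_0=e_1+e_2+Qe_3+e_4,\qquad\alpha=k_0-e_1,\qquad\beta=k_0-e_2,\\
\gamma_1=Pe_4,\qquad\gamma_2=Pe_1+e_3-Pe_4,
\end{gathered}
\]
where $Q\gg P\gg1$. Indeed, the form prescribed by (A3), with $\ell(e_i)=0$ for $i>4$,
tends to zero as $Q\to\infty$, and (A4) is checked after replacing $\alpha,\beta$ by
$-e_1,-e_2$. Thus any trigonometric polynomial produces diffusion once five suitable
cosines with arbitrary non-zero amplitudes are added to it.

\section{Normal form and strategy of the proof\label{Se:nf}}

Up to the unit of time, the flow on an energy level depends only on the ratio of
$\eps$ to the energy. After scalings and a translation we may therefore assume that
$|k_0|=1$ and that the harmonics $\pm k_0$ contribute $\eps(\cos q-1)$ to $H$, where
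$q=k_0\cdot\theta$. Put $p=k_0\cdot I$ and $\mu=\sqrt\eps$.

A bar and a hat denote the orthogonal projections onto $k_0^\perp$ and onto
$E=\{k_0,\gamma\}^\perp$. We write
\[
x=\bar\theta,\quad J=\bar I,\qquad y=\hat\theta,\quad A=\hat I,\qquad
\varphi=\bar\gamma\cdot x,\quad \mu\nu=\bar\gamma\cdot J,\qquad Y=(y,A).
\]
By (A2), the set $\varphi=0\pmod{2\pi}$ is a torus $\T_E$ with coordinate $y$. Its
characters are the vectors $\hat k$, $k\in L$.

\subsection{Choice of constants}

Fix $b\in(0,\frac14]$ such that $|m_k|\le1-b$ on $\cA'$ and $\ell\le1-b$ on
$\cA'\setminus\{\alpha,\beta\}$. The form $\ell_0(k)=\ell(k)-m_k$ depends on $\hat k$
only. For a multi-index $\bn=(n_k)_{k\in\cA'}$ let $|\bn|=\sum n_k$,
$\hat\bn=\sum n_k\hat k$ and $\|\bn\|=\sum n_k(1-m_k)$. Then
\begin{equation}\label{Eq:face}
\|\bn\|\ge b|\bn|,\qquad \|\bn\|\ge\ell_0(\hat\bn)+b\,(|\bn|-n_\alpha-n_\beta).
\end{equation}

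The letter $D$ stands for positive exponents which depend on $V$ only and may change
from line to line. The constants $c,C$ and those implied by $O(\cdot)$ may depend on
all the choices below, but not on $\eps$. A quantity is \emph{negligible} if it is
$O(\exp(-c\mu^{-2}))$. It remains so after multiplication by $e^{C/\mu}$. We make the
following choices, in this order.
\begin{enumerate}
\item An integer $j$, and with it $\kappa=j\alpha+\beta$ and $B=\ell_0(\kappa)$. We take
$j$ so large that $m_\kappa>1$ and $B$ is much larger than the finitely many exponents
$D$ which occur. Put $n_1=\lceil8B/b\rceil$.
\item A number $U=\eps^{-\vartheta}$, with $\vartheta>0$ so small that
$U^{D(n_1+1)}\le\eps^{-b/2}$.
\item An integer $r\ge Dj$ such that $U^{-2r}\le\eps^{5B}$.
\item A unit vector $I_*\in E$ such that $\hat k\cdot I_*\ne0$ for all $\hat k\ne0$, the
numbers $\omega=\alpha\cdot I_*$ and $\Delta=\kappa\cdot I_*$ are positive, $\Delta$ is
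sufficiently small, and
\begin{equation}\label{Eq:freq}
|\hat\bn\cdot I_*|\ge\Bigl(1-\frac1{2B}\Bigr)\omega
\qquad\text{if } |\bn|\le n_1\text{ and }\hat\bn\notin\Z\hat\kappa .
\end{equation}
\item A small $\delta>0$. All actions will lie within $O(\delta)$ of $I_*$.
\end{enumerate}
To find $I_*$, complete $\hat\alpha,\hat\kappa$ to a basis of the characters of $\T_E$.
Give the additional basis vectors frequencies close to $Q\omega,Q^2\omega,\dots$ with
$Q$ large. Then $\Delta$ can be made arbitrarily small while $\omega$ stays bounded away
from zero.

\subsection{The slow system}

Let $z_k=\eps V_ke^{ik\cdot\theta}$, $z=(z_k)_{k\in\cA}$ and $z'=(z_k)_{k\in\cA'}$.

\begin{lemma}[resonant normal form]\label{Le:nf}
In the complex domain $|I-I_*|<c$, $|z|<c$ there is a real exact symplectic change of
variables $\id+O(|z'|)$ after which
\[
H=H_*+O(|z|^{r+1}),\qquad H_*=\tfrac12|I|^2+\eps(\cos q-1)+Z .
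\]
The increments of the change, the remainder and $Z$ are analytic functions of $(z,I)$
which do not depend on $\eps$. The function $Z$ is $O(|z'|^2)$ and is independent of $y$.
Its quadratic part is
\[
-\frac12\sum_{k,l\in\cA',\ \hat k+\hat l=0}\frac{k\cdot l}{(k\cdot I)^2}\,z_kz_l .
\]
\end{lemma}

\begin{proof}
Polynomials in $z$ with coefficients analytic in $I$ form a graded Poisson algebra. Make
$r$ Lie transformations which remove the monomials whose total harmonic $k$ has
$\hat k\ne0$. The divisors $k\cdot I$ do not vanish near $I_*$. Hamilton's equations are
closed in the variables $(z,I)$, so no bound on $\Im\theta$ is needed. Every new monomial
contains a factor from $z'$, and by (A4) those with only one such factor are removed.
\end{proof}

We call $H_*$ the \emph{slow system}. It conserves $A$. With $p=\mu\tilde p$ and bounded
$\tilde p,\nu$, condition (A4) gives
\[
\begin{gathered}
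H_*=\tfrac12|A|^2+\eps\Bigl(\frac{\tilde p^2}2+\cos q-1+\frac{\nu^2}{2|\bar\gamma|^2}
+\eps\tilde Z\Bigr),\\
\tilde Z=Z_0(q,A)+2\Re\bigl(Z_1(A)e^{i(m_\gamma q+\varphi)}\bigr)+O(\mu),
\end{gathered}
\]
where $Z_1\ne0$. In the time $\mu t$ this is a regular perturbation of a pendulum and a
rotor, with $A$ as a parameter. Along the separatrix $q_0(t)=-4\arctan e^{\mu t}$, the
$\varphi$-dependent part of the Melnikov potential is
\[
2\Re\bigl(Z_1\mathcal M(\nu)e^{i\varphi}\bigr),\qquad
\mathcal M(\nu)=-\frac{m_\gamma}{\nu}\int_\R\dot q_0\,e^{i(m_\gamma q_0+\mu\nu t)}\,dt .
\]
The function $\mathcal M$ is analytic for $\nu>0$, is not identically zero, and tends to
zero at infinity. Fix $\nu_*>0$ at which $|\mathcal M|$ and its derivative do not vanish.
Fix also a strip width $\rho\gg1+\nu_*/|\bar\gamma|$.

Near the saddle and for $\nu$ close to $\nu_*$, the divisors $il\nu+l'$ with
$(l,l')\in\Z^2\setminus\{0\}$ are bounded away from zero. Hence Moser's normal form
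converges, uniformly in the parameters \cite{Mo,CG}. It gives exact symplectic coordinates,
which preserve $A$ and commute with translations of $y$, such that the symplectic form is
$dJ\wedge dx+\mu\,d\eta\wedge d\xi$ and
\begin{equation}\label{Eq:N0}
H_*=N_0(J,\xi\eta)=\tfrac12|J|^2+\eps\bigl(\xi\eta+O(\xi^2\eta^2)\bigr)+O(\eps^2).
\end{equation}
The equation $N_0(J,0)=\frac12$ determines $\nu=\nu(A)$. We work in the thin real shell
\[
\mathcal U=\{A:\ |A-I_*|<\delta,\ |\nu(A)-\nu_*|<\delta\}.
\]
From now on $A_0\in\mathcal U$, and $J_0=A_0+O(\mu)$ is the corresponding value of $J$.
All estimates are uniform in $A_0$.

We use $(\xi,\eta,Y)$ as coordinates on the section $\varphi=0$ of the energy level. On
$\xi=\eta=0$ the slow return map is a twist $T_0(y,A)=(y+\nabla h_0(A),A)$ with
\begin{equation}\label{Eq:h0}
\mu\nabla h_0(A)=2\pi A/\nu(A)+O(\eps),\qquad h_0''\ge1 .
\end{equation}
The inequality holds because $h_0=-2\pi\mu\nu(A)/|\bar\gamma|^2$ and $N_0(\cdot,0)$ is
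strongly convex.

\begin{lemma}[two homoclinic channels]\label{Le:channels}
For each $A_0$ the slow system has two transverse homoclinic orbits $\Gamma_1,\Gamma_2$,
defined up to translations of $y$. Given $\varrho=\eps^D$, they cross the section at points
$(\xi_i,0)$ and $(0,\eta_i)$ with $c\varrho\le|\xi_i|,|\eta_i|\le\varrho/8$ such that the
following holds. The Poincar\'e map $\Psi_i^*$ between these points satisfies
$|\partial\xi'/\partial\xi|\ge\eps^D$. The equation
\begin{equation}\label{Eq:scat}
\Psi_i^*(\xi,0,Y)=(0,\eta',Y')
\end{equation}
defines a twist $Y'=T_i(Y)=(y+\nabla h_i(A),A)$, and
\begin{equation}\label{Eq:shift}
\mathbf t:=\nabla(h_2-h_1)(A_0)=c_0\mu A_0+O(\mu^3),\qquad c\le|c_0|\le C .
\end{equation}
\end{lemma}

\begin{proof}
The orbits correspond to the maximum and the minimum of the Melnikov potential, and the
splitting has relative size of order $\eps$. The map $T_i$ is symplectic, preserves $A$ and
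commutes with translations, so it is a twist. Choose the crossings so that $\varphi$ makes
the same number of turns along both orbits.

To first order, the shift of $\varphi$ produced by a homoclinic excursion is
$\eps|\bar\gamma|^2$ times the $\nu$-derivative of the critical value of the Melnikov
potential \cite{DLS}. The two shifts thus differ by
$\pm4\eps|\bar\gamma|^2|Z_1|\,|\mathcal M|'+O(\mu^3)$. Since $\dot\varphi\approx\mu\nu$, the
flight times differ by a quantity of exact order $\mu$. Finally, $\dot y=A+O(\eps^2)$, and
$\dot y$ is the same for both orbits in the chart \eqref{Eq:N0}, outside which they spend a
time $O(1/\mu)$.
\end{proof}

The separatrix has a singularity at $t_*=i\pi/(2\mu)$. For $t=t_*+u$,
\[
e^{iq_0/2}=-\coth(\mu u/2),\qquad p_0:=\dot q_0=2i\mu/\sinh(\mu u).
\]
In the canonical coordinates $(u,P)$ given by $q=q_0(t_*+u)$ and $p=p_0+P/p_0$, the
Hamiltonian \eqref{Eq:H} takes the form
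\begin{equation}\label{Eq:inner}
\begin{gathered}
H=\tfrac12|J|^2+P+\frac{P^2}{2p_0^2}+\sum_{k\in\cA'}z_k,\\
z_k=\zeta_k(iu)^{-2m_k}\bigl(1+O(\mu^2u^2)\bigr)e^{i\bar k\cdot x},\qquad
\zeta_k=4^{m_k}e^{-i\pi m_k}V_k\,\eps^{1-m_k}.
\end{gathered}
\end{equation}

\begin{lemma}[complex time]\label{Le:complex}
The orbits $\Gamma_i(t)$ extend to the region $0\le\Im t\le\pi/(2\mu)$, $|t-t_*|\ge U/2$,
inside the domain of Lemma~\ref{Le:nf}. For $|t-t_*|\le3U$ the quantities $u-(t-t_*)$, $P$
and $J-J_0$ are $O(\eps^b)$. Along horizontal and vertical segments of this region lying
between the two crossings, the derivative of the slow flow is $O(\eps^{-D})$.
\end{lemma}

\begin{proof}
For $|t-t_*|\ge c/\mu$ use regular perturbation theory and \eqref{Eq:N0}. On the arc
$|t-t_*|=c/\mu$ we get $P=O(\mu^4)$, $J-J_0=O(\mu^3)$ and $u-(t-t_*)=O(\mu)$. Now continue
along rays towards $t_*$. Since $b\le\frac14$, we have
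$|Z|\le C|z'|^2\le C\eps^{2b}|u|^{-3}$. This bound persists when $u$ and $P$ are varied by
$c|u|$ and $|u|^{-2}$. Cauchy estimates and a continuity argument give
\[
P=O(\eps^{2b}|u|^{-3}),\qquad J-J_0=O(\eps^{2b}|u|^{-2}),\qquad
\dot u=1+O(\eps^{2b}|u|^{-1}).
\]
For the last claim let $l=\min(|t-t_*|,1/\mu)$. In the norm $|\delta\theta|+l|\delta I|$,
solutions of the variational equation grow at a rate at most $D/l$. The integral of this
rate is at most $D\log(1/\eps)$.
\end{proof}

\subsection{Outline}

The full system has an inner map $R$ and two scattering maps $S_1,S_2$, which are close to
$T_0,T_1,T_2$. Up to negligible errors we continue them to $\Im y=\pm s_1A_0$, where
\[
s_1=\frac{\pi}{2\mu}-\tau_1,\qquad \tau_1=\frac B\omega\log\frac1\eps .
\]
At this height the perturbation has size about $\eps^B$, and so do its harmonics
$\hat\alpha$ and $\hat\kappa$. By \eqref{Eq:shift}, the map $S_1^{-1}S_2$ is almost a small
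translation in the direction $A_0$. Averaging over this translation shows that, modulo
coboundaries, an analytic function is not much larger on the real domain than at the height
$s_1$. A first order computation at that height then shows that the derivatives of a
Gaussian along $\hat\alpha$ and $\hat\kappa$ are almost coboundaries.

\section{Passage near the singularity\label{Se:inner}}

Let $\Phi^t$ and $\Phi_*^t$ be the flows of $H$ and $H_*$. In the coordinates of
Lemma~\ref{Le:nf} and for $1\le\tau\le U$, define
\[
\Theta^\tau=\Phi_*^{-2U}\circ\Phi_*^{-i(U-\tau)}\circ\Phi^{2U}\circ\Phi_*^{i(U-\tau)}
\]
on the domain
\[
|u+U+iU|<\tfrac14,\qquad |P|,\,|J-J_0|<U^{-5},\qquad |\Im x+(U-\tau)A_0|<\rho .
\]
The variable $u$ goes round a rectangle. On the top side $\Im u\approx-\tau$ we follow the
true flow, using \eqref{Eq:inner}. The other three sides lie in the region $|u|\ge U/2$.

\begin{thm}\label{Thm:inner}
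For $\tau_1\le\tau\le U$ the map $\Theta^\tau-\id$ is $O(\eps^{B-2})$, and it differs by
$O(\eps^{3B})$ from a trigonometric polynomial in $y$ of bounded degree. If $\tau=\tau_1$ and
$P$ and $J-J_0$ are $O(\eps^b)$, then the harmonics $\hat\alpha$ and $\hat\kappa$ of its
$A$-component have modulus at least $\eps^{B+3}$.
\end{thm}

To prove the theorem we regard the $\zeta_k$ as independent complex parameters. By
\eqref{Eq:inner}, the map $\Theta^\tau-\id$ is analytic and bounded for $|\zeta|\le U^{-D}$,
and it vanishes at $\zeta=0$. A translation of $y$ is equivalent to a rotation of the
$\zeta_k$. Hence
\begin{equation}\label{Eq:taylor}
\Theta^\tau-\id=\sum_{\bn\ne0}c^\tau_\bn\,\zeta^\bn e^{i\hat\bn\cdot(y+i(U-\tau)A_0)},
\qquad|c^\tau_\bn|\le CU^{D|\bn|},
\end{equation}
where $c_\bn^\tau$ does not depend on $y$. We first compute two of the coefficients.

\begin{lemma}[two non-vanishing coefficients]\label{Le:coef}
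Let $\zeta^\bn=\zeta_\alpha$ or $\zeta^\bn=\zeta_\alpha^j\zeta_\beta$, and let $\tau_0=1/\Delta$.
At $P=0$, $J=J_0$ the $A$-component of $c^{\tau_0}_\bn$ is bounded away from zero as $\eps\to0$.
\end{lemma}

\begin{proof}
Set all parameters except $\zeta_\alpha,\zeta_\beta$ to zero. Then $Z=0$ by (A2). So we have
to find the increment of the normalised action $A$ along the top side. We use Hankel's formula
\begin{equation}\label{Eq:hankel}
\int_{\Im u=-\tau}(iu)^{-2m}e^{i\lambda u}\,du=\frac{2\pi\lambda^{2m-1}}{\Gamma(2m)},
\qquad m,\lambda>0 .
\end{equation}
The term linear in $\zeta_\alpha$ is $-i\hat\alpha\int z_\alpha\,dt$, up to end terms with
coefficients $O(U^{-2m_\alpha})$. The first case follows from \eqref{Eq:hankel}.

In the second case we compute modulo $\zeta_\alpha^{j+1}$ and $\zeta_\beta^2$. Repeat the
construction of Lemma~\ref{Le:nf}, but keep the monomials divisible by $z_\alpha^jz_\beta$. At
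the ends this changes the required coefficient by $O(U^{-2m_\kappa})$, which tends to zero.
All divisors are now at least $\omega/2$. Therefore the new normal form is valid along the
whole top side, with constants independent of $\Delta$. It reads
\[
\tfrac12|I|^2+\eps(\cos q-1)+G(z_{\pm k_0},I)\,z_\alpha^jz_\beta+O(|z|^{r+1}).
\]

We claim that $G(0,I)\ne0$ if $\kappa\cdot I=0$. The normalisation of
$\frac12|I|^2+z_\alpha$ takes a straight line $\theta^0(t)$ with velocity $I$ to the solution
\[
\theta=\theta^0+\frac{2i\alpha}{|\alpha|^2}\log\bigl(1+\sigma z_\alpha(\theta^0)\bigr),
\qquad \sigma=\frac{|\alpha|^2}{2(\alpha\cdot I)^2},
\]
of the equation $\ddot\theta=-i\alpha z_\alpha$. It turns $z_\beta$ into
$z_\beta(1+\sigma z_\alpha)^{-2\alpha\cdot\beta/|\alpha|^2}$. A further change linear in
$z_\beta$ alters the coefficient of $z_\alpha^jz_\beta$ only by a multiple of $\kappa\cdot I$.
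Thus
\[
G(0,I)=\binom{-2\alpha\cdot\beta/|\alpha|^2}{j}\sigma^j\ne0 ,
\]
because $\alpha\cdot\beta>0$. On the top side $|u|\ge\tau_0/2$. So for $\delta\ll\Delta$ we
have $G=G_0(1+O(\Delta))$ there, where $G_0$ is a constant bounded away from zero.

Next use coordinates which are constant along the flow with $\zeta=0$. The action $A$ is one
of them. Each relevant Taylor coefficient of the remainder is $O(|u|^{2-2(r-j)})$ on a
neighbourhood of radius $|u|^{-D}$, so its derivatives of order at most $j+1$ are
$O(|u|^{Dj-2r})$. Hence the remainder contributes $O(\Delta^{2r-Dj})=O(\Delta^{2m_\kappa})$
to the coefficient of $\zeta_\alpha^j\zeta_\beta$.

The term with $G$ contributes $-i\hat\kappa\int Gz_\alpha^jz_\beta\,dt$, taken along the
unperturbed orbit. The frequency $\bar\kappa\cdot J_0$ lies in $[\Delta/2,2\Delta]$, and
$\int|u|^{-2m_\kappa}|du|=O(\Delta^{2m_\kappa-1})$. By \eqref{Eq:hankel} this contribution has
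exact order $\Delta^{2m_\kappa-1}$. It dominates when $\Delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:inner}]
For the actual values of the parameters, $|\zeta^\bn|$ has exact order $\eps^{\|\bn\|}$. By
\eqref{Eq:face}, the terms of \eqref{Eq:taylor} with $|\bn|>n_1$ sum to $O(\eps^{3B})$.

Let $|\bn|\le n_1$. For $|u|\ge U/2$ the two Hamiltonians differ by $O(U^{-2r})$, and so
$c_\bn^U=O(\eps^{4B})$. For the same reason we may replace vertical pieces of the slow flow of
length at most one by the true flow, which commutes with $\Phi^{2U}$. This gives
\[
c_\bn^{\tau+\sigma}=e^{-\sigma\hat\bn\cdot A_0}c_\bn^\tau+O(\eps^{4B}),\qquad0\le\sigma\le1 .
\]
If $\hat\bn\cdot A_0\le0$, we iterate this relation from $\tau=U$ and obtain
$c^\tau_\bn=O(\eps^{3B})$. If $\hat\bn\cdot A_0>0$, we iterate it from $\tau_0$ and obtain
\begin{equation}\label{Eq:decay}
c^\tau_\bn=e^{-(\tau-\tau_0)\hat\bn\cdot A_0}c_\bn^{\tau_0}+O(\eps^{3B}).
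\end{equation}
In the latter case there are two possibilities. Either $\hat\bn$ is a positive multiple of
$\hat\kappa$, and then $\|\bn\|\ge B$ by \eqref{Eq:face}. Or the exponential in
\eqref{Eq:decay} is $O(\eps^{B-1})$, by \eqref{Eq:freq}. This proves the upper bound.

By \eqref{Eq:face}, every other monomial with $\hat\bn=\hat\alpha$ or $\hat\bn=\hat\kappa$ is
smaller than the one in Lemma~\ref{Le:coef} by a factor $O(\eps^b)$. Changing $P$ and $J$ by
$O(\eps^b)$ changes $c^{\tau_0}_\bn$ by $O(\eps^{b/2})$. Hence the two harmonics have exact
orders $\eps^{1-m_\alpha}e^{-\tau_1\alpha\cdot A_0}$ and $\eps^Be^{-\tau_1\kappa\cdot A_0}$.
Both exceed $\eps^{B+2}$ when $\Delta$ and $\delta$ are small.
\end{proof}

\section{Scattering maps in a wide complex domain\label{Se:scat}}

\subsection{Analytic continuation}

Let $\omega_0=\partial_JN_0(J_0,0)=J_0+O(\mu^3)$. The next lemma is proved in
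Appendix~\ref{App:nf}.

\begin{lemma}[normal form near the saddle]\label{Le:saddle}
For a suitable $\varrho=\eps^D$ there is a real exact symplectic change of variables
$\id+O(\eps^{r-D})$ on
\[
\mathcal P=\{|\xi|,|\eta|<\varrho,\ |J-J_0|<\varrho^2,\ |\Im x|<\rho\}
\]
after which $H=N(J,x,\xi\eta)+O(e^{-\mu^{-4}})$. The function $N-N_0$ extends analytically to
the translates of $\mathcal P$ by $x\mapsto x+is\omega_0$, $|s|\le2/\mu$, and it is
$O(\eps^{r-D})$ there.
\end{lemma}

We call these coordinates the \emph{chart at $A_0$}. Let $R$ be the return map of $N$ to
$\varphi=0$ on the set $\xi=\eta=0$, $N=\frac12$. Let $\Psi_i$ be the true Poincar\'e map along
$\Gamma_i$ for the section $\varphi=0$, $H=\frac12$ of this chart. Define $S_i^0$ by
\eqref{Eq:scat} with $\Psi_i$ in place of $\Psi_i^*$. Finally, for $\varrho_1=\eps^D$ put
\[
\begin{aligned}
\mathcal W&=\{|A-A_0|<\varrho_1,\ \dist(\Im y,[-s_1,s_1]A_0)<1\},\\
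\mathcal T&=\{|A-A_0|<\varrho_1,\ |\Im y+s_1A_0|<1\},
\end{aligned}
\]
and let $\mathbf e_k=\exp\bigl(ik\cdot(y+is_1A_0)\bigr)$ for a character $k$ of $\T_E$.

\begin{thm}[complex scattering maps]\label{Thm:scat}
There are real-analytic maps $S_1,S_2$ on $\mathcal W$, negligibly close to $S_1^0,S_2^0$ for
$|\Im y|<1$, such that on $\mathcal W$
\[
R=T_0+O(\eps^{4B}),\qquad S_i=T_i+O(\eps^{B-D}).
\]
On $\mathcal T$ the map $S_1$ is negligibly close to a symplectic map. There its increment of
$A$ differs by $O(\eps^{2B-D})$ from a sum $\sum_{|k|\le C}a_k(A)\mathbf e_k$ with
$|a_{\hat\alpha}|,|a_{\hat\kappa}|\ge\eps^{B+4}$.
\end{thm}

\begin{proof}
The bound for $R$ follows from Lemma~\ref{Le:saddle}. Let $\Phi_N^t$ be the flow of $N$. For
$0\le s\le s_1$, composing the chart with $\Phi_N^{is}$ gives a complex symplectic chart which
covers the tube $|\Im y+sA_0|<3$. In this chart we still have $H=N+O(e^{-\mu^{-4}})$. Let
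$\Psi_i^s$ be the true Poincar\'e map for the section $\varphi=0$, $H=\frac12$ of this chart.
Its orbits follow $\Gamma_i$ along the line $\Im t=s$, and $\Im x$ is bounded on them.

Put $\tau=\pi/(2\mu)-s$. Where $|t-t_*|\ge U/2$, the vector fields of $H$ and $H_*$ differ by
$O(\eps^{5B})$. If $\tau\ge U$, Lemma~\ref{Le:complex} gives $\Psi_i^s=\Psi_i^*+O(\eps^{3B})$.
If $\tau<U$, it shows that, up to $O(\eps^{3B})$, the map $\Psi_i^s$ consists of three steps:
the slow flow to the time $t_*-U-iU$, the map $\Theta^\tau$, and the slow flow to the section.
The two slow steps commute with translations of $y$, preserve $A$ and have derivatives
$O(\eps^{-D})$. These statements hold on neighbourhoods of radius $\eps^D$ in $(\xi,\eta,A)$.

By Theorem~\ref{Thm:inner}, $\Psi_i^s=\Psi_i^*+O(\eps^{B-D})$. By Lemma~\ref{Le:channels} and
the implicit function theorem, equation \eqref{Eq:scat} for $\Psi_i^s$ defines a symplectic map
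$S_i^s=T_i+O(\eps^{B-D})$ on the tube $|\Im y+sA_0|<2$. For $s=s_1$ its increment of $A$ is, up
to $O(\eps^{3B})$, that of $\Theta^{\tau_1}$ at a point $O(\eps^{B-D})$-close to $\Gamma_i$.
Moving this point onto $\Gamma_i$ changes the increment by $O(\eps^{2B-D})$. So
Theorem~\ref{Thm:inner} gives the claims about $a_k$ for $S_1^{s_1}$.

If $|s-s'|\le\frac12$, then $\Phi_N^{i(s-s')}$ differs from the true flow by
$O(e^{-c\mu^{-4}})$. Since the true flows for real and imaginary times commute, $S_i^s$ and
$S_i^{s'}$ agree with this accuracy on their common domain. We extend the family to $s<0$ by
complex conjugation. Lemma~\ref{Le:patch}, applied to $S_i^s-T_i$, provides $S_i$.
\end{proof}

\subsection{Cross form of the return maps}

Choose an integer $M$ of order $\eps^{-D}$ such that $M\ge\mu^{-4}$ and $2Mh_0''+h_i''\ge1$.
Then decrease $\varrho_1$, keeping it of the form $\eps^D$, so that the maps
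\[
g_0=R^{2M},\qquad g_1=R^MS_1R^M,\qquad g_2=R^MS_2R^M,\qquad g_3=R^{2M+1}
\]
change $\Im y$ by $o(1)$. Let $\Pi$ be the true return map to the section near the saddle. We
call $\Pi^{2M}$, $\Pi^M\Psi_1\Pi^M$, $\Pi^M\Psi_2\Pi^M$ and $\Pi^{2M+1}$ the \emph{moves} number
$0,1,2,3$. If $|A_0'-A_0|\ll\varrho_1$, move number $4$ consists of $M$ returns in the chart at
$A_0$, the passage to the section of the chart at $A_0'$, and $M$ returns in that chart.

\begin{lemma}[cross form]\label{Le:cross}
For $|\eta|,|\xi'|\le\varrho/4$, $|A-A_0|<\varrho_1$ and $|\Im y|<\frac12$, the move number $e$
can be written as $(\xi,\eta,Y)\mapsto(\xi',\eta',Y')$, where $\xi$, $\eta'$ and $Y'-g_e(Y)$ are
analytic functions of $(\xi',\eta,Y)$, negligible together with their first derivatives. Here
$g_4=T_0^{2M}+O(\eps^{3B})$. For $\eta=\xi'=0$ the map $Y\mapsto Y'$ is exact symplectic.
\end{lemma}

\begin{proof}
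Consider $\Pi^M$ with $\varphi$ as time. Write the boundary value problem as a system of integral
equations, integrating $\eta,Y$ forwards and $\xi$ backwards \cite{Sh}. Up to terms
$O(\eps^{r-D})$ the system is triangular: $A$ is constant, $(\xi,\eta)$ obey a weakly nonlinear
saddle equation which depends on $A$, and $y$ is a quadrature. Hence the system is a contraction
in a supremum norm with weights $\eps^{\pm D}$.

The solution is negligibly close to the one for $N$. For $N$ the product $\xi\eta$ is constant,
and this product, the initial $\xi$ and the final $\eta$ are all $O(e^{-cM})$. This gives the
cross form of $\Pi^M$, with $R^M$ in place of $g_e$. The implicit function theorem joins two such
passages through the middle map. For $e=1,2$ the joining equation is \eqref{Eq:scat} for
$\Psi_i$, up to negligible terms. The bounds on derivatives follow from Cauchy estimates.

Every move preserves the integrals of $A\,dy+\mu\eta\,d\xi$ over loops. The second term of this
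form vanishes on both hyperplanes $\eta=0$ and $\xi=0$, which gives the last claim.
\end{proof}

\section{Drift of the actions\label{Se:drift}}

\subsection{Coboundaries}

Fix $\varrho_2=\eps^D\ll\varrho_1$, with an exponent much larger than those used so far. Let
$\chi$ be the multiple of $\exp\bigl(-(A-A_0)^2/(\mu\varrho_2)^2\bigr)$ which has unit integral
in $Y$. Let $\mathcal W_\sigma$ and $\mathcal T_\sigma$ be the domains $\mathcal W$ and
$\mathcal T$ with the radii $\varrho_1$ and $1$ replaced by $\sigma\varrho_2$ and $\sigma$. For a
map $g$ put
\[
g^\sharp F=\frac{\chi\circ g}{\chi}\;F\circ g .
\]
We say that $F$ is a \emph{coboundary up to $\lambda$} if, on the real part of its domain,
\begin{equation}\label{Eq:cob}
\chi F=\sum_{e=0}^3(\psi_e\circ g_e-\psi_e)+\mathcal E,\qquad\int|\mathcal E|\,dY\le\lambda ,
\end{equation}
where the $\psi_e$ are supported in $|A-A_0|\le\varrho_2$ and have $C^1$ norms at most $e^{C/\mu}$.

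The maps $R,S_1,S_2$ are words of length $O(\eps^{-D})$ in the $g_e^{\pm1}$. Let $g$ be any such
word, and let $G$ be analytic and bounded by $e^{C/\mu}$ on some $\mathcal W_\sigma$. By
telescoping, $g^\sharp G-G$ is a coboundary up to a negligible error. The error comes from cutting
off the tails of $\chi$.

\begin{lemma}[averaging at a complex height]\label{Le:cob}
Fix $\sigma\in(0,1)$. Let $F$ be analytic, with $|F|\le e^{C/\mu}$ on $\mathcal W_\sigma$ and
$|F|\le1$ on $\mathcal T_\sigma$.
\begin{itemize}
\item[(a)] $F$ is a coboundary up to a constant $C$.
\item[(b)] If $F=f(A)\mathbf e_k$ with $0<|k|\le C$, then $F$ is a coboundary up to $\eps^{B-D}$.
\item[(c)] If in addition $\dist(k\cdot\nabla h_0(A_0),2\pi\Z)\ge c$, then $F$ is a coboundary up to
$\eps^{3B}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g=S_1^{-1}S_2$, and let $\mathbf t$ be the vector \eqref{Eq:shift}. Split the Fourier series
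of $F$ as $F^0+F^1+F^2$, according to whether $|k\cdot\mathbf t|$ lies in $[0,\mu^3]$,
$(\mu^3,1]$ or $(1,\infty)$.

The harmonics of $F^0$ satisfy $s_1|k\cdot A_0|\le C\mu(1+|k|)$. So the bound on
$\mathcal T_\sigma$ gives $|F^0|\le C$ on the real domain. The harmonics of $F^2$ satisfy
$s_1|k\cdot A_0|+|k|\ge c\mu^{-2}$. So the bound on $\mathcal W_\sigma$ shows that $F^2$ is
negligible on the real domain.

Solve $G(y+\mathbf t,A)-G(y,A)=F^1$. The divisors are at least $c\mu^3$. Then
\[
F^1=(g^\sharp G-G)+F_{\rm new},\qquad F_{\rm new}=G(y+\mathbf t,A)-g^\sharp G .
\]
The map $g$ differs from the translation by $O(\varrho_2\eps^{-D})$ in $y$ and by $O(\eps^{B-D})$
in $A$, where $D$ does not depend on $\varrho_2$. Decrease $\sigma$ by $c\mu^2$. By Cauchy
estimates and the choice of $\varrho_2$ and $B$, the supremum of $F_{\rm new}$ is at most half that
of $F$, on $\mathcal W_\sigma$ and on $\mathcal T_\sigma$ separately. After $\mu^{-2}$ repetitions
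the last term is negligible, and the terms $F^0$ are bounded by a geometric series. This proves (a).

For (b) put $G=F/(e^{ik\cdot\nabla(h_2-h_1)(A)}-1)$. The divisor has exact order $\mu$, because
$k\cdot I_*\ne0$. Then $F-(g^\sharp G-G)=O(\eps^{B-D})$ on $\mathcal T_{\sigma/2}$, and (a) applies
to this difference. For (c) use $R$ and $h_0$ in the same way.
\end{proof}

\begin{lemma}[two directions of drift]\label{Le:dir}
Let $k=\hat\alpha$ or $k=\hat\kappa$, and suppose that $\dist(k\cdot\nabla h_0(A_0),2\pi\Z)\ge c$.
Then $k\cdot\nabla\chi/\chi$ is a coboundary up to $\eps^{B-D}$.
\end{lemma}

\begin{proof}
All estimates in this proof refer to $\mathcal T_{1/2}$. The functions involved are at most
$e^{C/\mu}$ on $\mathcal W_{1/2}$. Write $g=T_1^{-1}S_1$ as $(y,A)\mapsto(y+v,A+a)$. Since $g$ is
almost symplectic, the form $a\cdot dy-v\cdot dA$ is closed up to $O(\eps^{2B-D})$. With this
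accuracy $v$, like $a$, is a trigonometric polynomial of bounded degree, and the coefficients of
$\mathbf e_k$ are
\[
a_k=kf,\qquad v_k=i\nabla f,\qquad\text{where }f=k\cdot a_k/|k|^2 .
\]
By Theorem~\ref{Thm:scat}, $|f|\ge\eps^{B+5}$. Put $F_0=\mathbf e_{-k}/f$ and
$F=F_0\circ T_1^{-1}$. Then
\[
S_1^\sharp F-F=(F_0-F)+\chi^{-1}(a\cdot\partial_A+v\cdot\partial_y)(\chi F_0)+O(\eps^{B-D}).
\]
The left side is a coboundary up to a negligible error. Lemma~\ref{Le:cob}(c) applies to a multiple
of $F_0-F$, and Lemma~\ref{Le:cob}(a) to a multiple of the error term. Up to another error of the
same size, the middle term is a trigonometric polynomial of bounded degree and of size
$O(\eps^{-D})$. Lemma~\ref{Le:cob}(b) removes its non-zero harmonics. Its mean value is
\[
\chi^{-1}\Bigl(f\,k\cdot\nabla\frac\chi f+\frac\chi f\,k\cdot\nabla f\Bigr)
=\frac{k\cdot\nabla\chi}{\chi}.\qedhere
\]
\end{proof}

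\subsection{A path through the resonances}

Let $\mathcal L$ be the plane through $I_*$ parallel to $\hat\alpha$ and $\hat\kappa$. It meets
the unit sphere in a circle, because $\omega\ne0$. On $\mathcal U\cap\mathcal L$ consider the
functions
\[
X_1=\hat\alpha\cdot\nabla h_0/2\pi,\qquad X_2=\hat\kappa\cdot\nabla h_0/2\pi .
\]
Use $\nu$ and the angle on the circle as coordinates. By \eqref{Eq:h0}, the map $\mu(X_1,X_2)$
converges in $C^1$ to the local diffeomorphism $(\alpha\cdot A,\kappa\cdot A)/\nu$. So $X_1,X_2$ are
coordinates which cover a disc of radius $c/\mu$ around $(\omega,\Delta)/(\mu\nu_*)$. The derivatives
of $\nu$ along $\hat\alpha$ and $\hat\kappa$ have exact order $1/\eps$, while those of the angle are
bounded. Hence both directions are almost radial in the $X$-plane, and their slopes lie between
$\Delta/(2\omega)$ and $1$.

Divide the $X$-plane into unit squares along the lines where $X_1$ or $X_2$ is an integer. The
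\emph{core} of a square is the set of its points at distance at least $\Delta/(20\omega)$ from the
sides. In a core Lemma~\ref{Le:dir} applies to both directions, and so to all their linear
combinations. Through the midpoint of a side $X_1\in\Z$ draw the segment in the direction
$\hat\kappa$ along which $X_1$ varies by $\pm\frac14$. It joins the two adjacent cores, and the lemma
applies to $\hat\kappa$ along it. A side $X_2\in\Z$ is crossed in the same way in the direction
$\hat\alpha$.

Let $\mathcal C$ be a short arc of the circle around $I_*$, independent of $\eps$. Given
$I',I''\in\mathcal C$, we obtain a polygonal path of bounded length whose ends are $O(\mu)$-close to
$I'$ and $I''$, and along which Lemma~\ref{Le:dir} applies to the direction of the path. Divide it by
points $A_0,\dots,A_K$ into steps of length at most $\varrho_2^3$, with $K=O(\eps^{-D})$. Let $\chi_l$
be the Gaussian centred at $A_l$, with its negligible tails cut off.

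In the chart at $A_l$, the difference $\chi_{l+1}-\chi_l$ has the form of the right side of
\eqref{Eq:cob}. The error is at most
\[
\eps^{B-D}+C|A_{l+1}-A_l|^2(\mu\varrho_2)^{-2},
\]
and the sum of these errors tends to zero. We take real parts and rename $-\psi_e\circ g_e$ as
$\psi_e$. To the move from the chart at $A_l$ to the chart at $A_{l+1}$ we assign the function
$\psi_4=\chi_{l+1}$. On the disjoint union $\mathcal Y$ of the real $Y$-domains of the charts we obtain
\begin{equation}\label{Eq:flow}
\sum_e\bigl(\psi_e\circ g_e^{-1}-\psi_e\bigr)=\chi_K-\chi_0+\mathcal E,\qquad
\int_{\mathcal Y}|\mathcal E|=o(1),
\end{equation}
where the sum runs over the moves of all charts.

\subsection{Almost invariant functions}

We need the functions in \eqref{Eq:flow} to be non-negative. For this purpose we use the following
form of \cite[Theorem 5.1]{GV}. Let an exact symplectic map have a generating function
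$Pq+\mathsf S(P,q)$ with $|\nabla\mathsf S|\le\epsilon$ on a fixed complex neighbourhood of a real
domain. If $\epsilon$ is small, the map is $O(e^{-c/\epsilon})$-close on that domain to the time-one
map of a Hamiltonian $\mathsf H$, which is periodic in the angles and satisfies
$\nabla\mathsf H=\nabla\mathsf S+O(\epsilon^2)$.

\begin{lemma}\label{Le:inv}
For $e=0,\dots,3$ there is a function $\sigma_e\ge0$, with $C^1$ norm $O(\eps^{-D})$ and support in
$|A-A_0|\le\varrho_1/2$, such that $\sigma_e\ge1$ for $|A-A_0|\le\varrho_1/4$ and
$\sigma_e\circ g_e-\sigma_e$ is negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{Le:cross} we may replace $g_e$ by an analytic exact symplectic map $g$. It is
$O(\eps^{B-D})$-close to the twist generated by a function $h$ with $1\le h''\le\lambda$, where
$\lambda=\eps^{-D}\ge\max(\mu^{-2},\varrho_1^{-1})$.

Let $|A'-A_0|\le\varrho_1/4$ and $Q=\lambda^5$. By Dirichlet's theorem and convexity, the twist has a
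torus $A=A_*$ of some period $l\le Q^{n-2}$ with $|A'-A_*|\le C/(lQ)$. Put
$A=A_*+\mathsf a/(l\lambda^3)$. For $|\mathsf a|<3$ and $|\Im y|<\frac14$ the map $g^l$ is
$O(\lambda^{-2})$-close to the identity. Its generating function is given by
$\mathsf S=\mathsf S_0(\mathsf a)+O(\eps^{B-D})$, where on the real domain
\[
\tfrac12|\mathsf a|^2\le\lambda^3\mathsf S_0\le\tfrac12\lambda|\mathsf a|^2 .
\]
The embedding theorem gives $\mathsf H=\mathsf S_0+O(\lambda^{-4})$ such that
$\mathsf H\circ g^l-\mathsf H$ is negligible.

Let $\phi\ge0$ be smooth, equal to $1$ below $\frac1{32}$ and to $0$ above $\frac1{16}$. Then
$\phi(\lambda^3\mathsf H)$ vanishes for $|\mathsf a|\ge\frac12$ and equals $1$ for
$|\mathsf a|\le1/\lambda$. Since $|\mathsf a(A')|\le C\lambda^{-2}$, the function
$\sum_{i=0}^{l-1}\phi(\lambda^3\mathsf H)\circ g^i$ is at least $1$ on a ball of radius $\eps^D$ around
$A'$. It is invariant up to a negligible error. Sum these functions over an $\eps^D$-net of points $A'$.
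\end{proof}

Adding $e^{C/\mu}\sigma_e$ to $\psi_e$ changes $\mathcal E$ negligibly. From now on all $\psi_e$ in
\eqref{Eq:flow} are non-negative.

\subsection{Construction of the orbit}

Let $\mathcal E_\pm$ be the positive and negative parts of $\mathcal E$. By \eqref{Eq:flow}, the two
expressions
\[
w=\sum_e\psi_e+\chi_K+\mathcal E_++e^{-1/\mu}
=\sum_e\psi_e\circ g_e^{-1}+\chi_0+\mathcal E_-+e^{-1/\mu}
\]
define the same function on $\mathcal Y$. All functions here, and also $1/w$, have Lipschitz norms at
most $e^{C/\mu}$.

Take a point $Y_0$ in the first chart and the curve $\{\eta=0,\ Y=Y_0,\ |\xi|\le\varrho/4\}$. Suppose
that a curve is a graph over $\xi$ with negligible $\eta$ and negligible slope, and lies over the
support of $\psi_e$ up to a negligible error. By Lemma~\ref{Le:cross} and the contraction principle, the
move $e$ maps a piece of it onto another graph of the same kind. So a word $e_1\dots e_t$ produces a
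sequence of curves. Let $Y_i$ be the value of $Y$ at $\xi=0$ on the $i$-th curve. It depends only on
$Y_0$ and $e_1,\dots,e_i$, and $Y_i-g_{e_i}(Y_{i-1})$ is negligible. The point $\xi=0$ of the last curve
is the end of a true orbit segment which meets all the previous curves.

We now define a random process. Choose $Y_0$ with density $\chi_0$. At a point $Y_t$, make the move $e$
with probability $\psi_e/w$, stop with \emph{success} with probability $\chi_K/w$, and stop with
\emph{failure} otherwise. We claim that for every function $\phi\ge0$ and every $t_0\le e^{C/\mu}$
\begin{equation}\label{Eq:green}
\mathbb E\sum_{t\le t_0}\frac{\phi(Y_t)}{w(Y_t)}\le2\int_{\mathcal Y}\phi ,
\end{equation}
where the sum is over the points visited.

The contribution of a word $e_1\dots e_t$ to the left side is
\[
\int\frac{\chi_0(Y_0)}{w(Y_0)}\;\prod_{i=1}^t\frac{\psi_{e_i}(Y_{i-1})}{w(Y_i)}\;\phi(Y_t)\,dY_0 .
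\]
The map $Y_0\mapsto Y_t$ is symplectic, because the orbit segment starts on $\eta=0$ and ends on $\xi=0$.
To invert it, pull back the curve $\{\xi=0,\ Y=Y_t\}$ through the moves. This gives graphs over $\eta$
with negligible slope, which contain the points of the orbit segment. Let $Y_i'$ be the value of $Y$ at
$\eta=0$ on the $i$-th of these graphs. It depends only on $Y_t$ and $e_{i+1},\dots,e_t$, and it is
negligibly close to $Y_i$. Moreover $Y_0'=Y_0$. So the map is injective, and we may integrate with respect
to $Y_t$.

The $i$-th factor of the product is at most $q_{e_i}(Y_i')$, where $q_e$ is $(\psi_e\circ g_e^{-1})/w$
plus a negligible constant. At each point at most five moves arrive, and $\chi_0/w+\sum_eq_e$ exceeds $1$
by at most a negligible amount. Fix the end point and sum over all words of length at most $t_0$, reading
each word from its last letter. The total weight is at most $2$, which proves \eqref{Eq:green}.

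Take $t_0=\lceil8\int w\rceil\le e^{C/\mu}$. With $\phi=w$, inequality \eqref{Eq:green} shows that the
process lasts longer than $t_0$ steps with probability at most $\frac14$. With
$\phi=\mathcal E_++e^{-1/\mu}$, it shows that the process fails within $t_0$ steps with probability $o(1)$.
Hence it succeeds within $t_0$ steps with positive probability.

A successful word gives a true orbit on the level $H=\frac12$ from the chart at $A_0$ to the chart at $A_K$.
In these charts $I=I'+O(\mu)$ and $I=I''+O(\mu)$ respectively. Each move takes a time $O(\eps^{-D})$, so the
total time is at most $e^{C/\mu}$. Theorem~\ref{Thm:main} is proved.

\section{Final comments and conclusions\label{Se:final}}

{\bf\em The time scale.}
Let $T(\eps)$ be the shortest time needed for a small fixed drift on the level $H=\frac12$. The Nekhoroshev
estimate \cite{LN} and Theorem~\ref{Thm:main} give
\[
\exp\bigl(c\,\eps^{-1/(2n)}\bigr)\le T(\eps)\le\exp\bigl(C\eps^{-1/2}\bigr).
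\]
Thus the true stability time of the rotor chain is exponential in a power of $1/\eps$. We do not claim that
the exponent $\frac12$ is optimal, since the proof makes no use of the dominant harmonics.

{\bf\em Symplectic maps.}
Near $\mathcal C$, the isoenergetic return map with respect to a fast angle is an analytic quasi-integrable
exact symplectic map with convex integrable part. Theorem~\ref{Thm:main} therefore provides families of the
kind studied in \cite{GV}, in dimension six and higher, which are unstable for every small $\eps$.

{\bf\em What remains open.}
The arc $\mathcal C$ does not depend on $\eps$, but it is short, because it avoids further resonances of
bounded order. The transversality of the homoclinic channels comes from the second resonance $\gamma$. For
this reason the proof does not cover three degrees of freedom or four-dimensional maps.

\appendix

\section{Normal form near the saddle\label{App:nf}}

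We prove Lemma~\ref{Le:saddle}. In the coordinates \eqref{Eq:N0} we have $H=N_0+O(\eps^r)$. On the domain
$\mathcal P$ with doubled radii,
\[
N_0=\mathrm{const}+\Lambda+O(\varrho^4),\qquad\Lambda=\omega_0\cdot J+\mu\lambda_0\xi\eta,
\]
where $\lambda_0$ is real and $\lambda_0/\mu\to1$. The monomial $\xi^l\eta^{l'}e^{i\bar k\cdot x}$ has the
divisor $i\bar k\cdot\omega_0+\lambda_0(l-l')$. Call it resonant if this divisor is at most $\mu^2$ in modulus.
Then $l=l'$ and $|\bar k\cdot\omega_0|\le\mu^2$.

Suppose that $H=N_0+N'+f$, where $N'=O(\eps^{r-D})$ is resonant. Add the resonant part of $f$ to $N'$, and
remove the rest by a Lie transformation which solves the homological equation for $\Lambda$. Shrink each radius
by the fraction $c\mu^4$. The generating function is $O(\mu^{-D}|f|)$. The new remainder consists of its
brackets with $N_0-\Lambda+N'$ and with terms of size $O(\mu^{-D}|f|)$. A bracket costs a factor
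$\mu^{-D}\varrho^{-2}$, so the new remainder is $O(\mu^{-D}\varrho^2|f|)$, where $D$ does not depend on
$\varrho$. Choose $\varrho$ so that this is less than $|f|/e$, and make $\lceil\mu^{-4}\rceil$ steps.

Finally, for $|s|\le2/\mu$ the translation by $is\omega_0$ multiplies each resonant monomial by a bounded factor.
This gives the extension of $N-N_0$.

\section{Patching almost compatible functions}

\begin{lemma}\label{Le:patch}
For $|s|\le s_1$ let $F_s$ be analytic, periodic and bounded by $1$ on the tube $|\Im y+sA_0|<2$. Suppose that
$F_s-F_{s'}=O(e^{-c\mu^{-4}})$ on the common domain whenever $|s-s'|\le\frac12$. Then a partial sum $F$ of the
Fourier series of $F_0$ satisfies $F-F_s=O(e^{-c\mu^{-3}})$ for $|\Im y+sA_0|<1$ and all $s$.
\end{lemma}

\begin{proof}
Pass from $0$ to $s$ in $O(1/\mu)$ steps. The $k$-th Fourier coefficients of $F_0$ and $F_s$ differ by at most
$C\mu^{-1}\exp(-c\mu^{-4}+C|k|/\mu)$. Truncate both series at $|k|\le c'\mu^{-3}$ with $c'$ small. The two
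truncations are then $O(e^{-c\mu^{-4}/2})$-close on the tube. On the smaller tube the tail of $F_s$ is
$O(e^{-c'\mu^{-3}/2})$.
\end{proof}

\end{document}
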